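\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\dens}{\varrho}
\newcommand{\hn}{\hat\nabla}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\Lie}{\mathcal L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\vu}{\bm u}
\newcommand{\ve}{\bm e}
\newcommand{\vx}{\bm x}
\newcommand{\vnu}{\bm\nu}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Div}{div}

\title{Bow shocks with sonic surfaces at prescribed blunt bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the blunt body problem for steady irrotational flow at large Mach number. For a prescribed smooth blunted wedge or cone, in any dimension and with no symmetry of the nose, there is a global flow with a detached shock. It passes from subsonic to supersonic through a regular sonic surface whenever the far field is supersonic, has weak type at infinity, and is unique among flows with thin regular shock layers. We also obtain the flow over the front of any bounded convex body of positive curvature, such as a sphere.
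\end{abstract}

\maketitle

\section{Introduction}

Consider a uniform supersonic stream of ideal gas meeting a solid body with a rounded nose. A \emph{bow shock} stands ahead of the body. Behind it the gas is subsonic near the stagnation point and accelerates along the wall. Unless the wall remains very steep, the gas then crosses a \emph{sonic surface} and leaves at supersonic speed. The \emph{blunt body problem} asks for this flow when the body and the upstream state are given. It is a free boundary problem for a nonlinear equation that changes type on an unknown surface.

If the body is asymptotic to a wedge there are two candidates for the far field, the weak-type and the strong-type oblique shock \cite{CF}. The weak type is the one usually observed.

Formal and numerical solutions are classical \cite{HP,VD}, but the rigorous results are planar and subsonic. Detached shocks ahead of a sharp wedge are treated, in a bounded domain, in \cite{CCJ}. Bae and Xiang \cite{BX} construct global flows past given symmetric blunt wedges at large Mach number, with strong type at infinity. Elling \cite{E} obtains the weak type, for every Mach number above $1$, by a hodograph method. There the wedge is an output of the construction, and the flow behind the shock is again subsonic.

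More is known for attached shocks; see \cite{CXY,LWY} for cones. Hu and Zhang \cite{HZ} and Hu and Qu \cite{HQ} treat sharp bodies with large bending and purely supersonic flow. They perturb from the limit of infinite Mach number in which the shock lies on the wall, which is also our starting point. Near the same limit Hu \cite{H} finds approximate solutions for subsonic flow along sharp convex wedges. Both \cite{HQ} and \cite{H} single out the blunt body with a sonic line as an outstanding problem.

In this article we solve that problem for all sufficiently large Mach numbers. The body is prescribed, its nose need not be symmetric, and the dimension is arbitrary. To our knowledge this is the first existence proof for irrotational flow past a prescribed smooth blunt body that includes the sonic transition, and the first for a bow shock in three-dimensional irrotational flow. When the far field is subsonic it gives weak-type flows as in \cite{E}, now for given wedges.

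Sections \ref{s:eq}--\ref{s:thin} fix the setting. Section \ref{s:main} states the results and outlines the difficulties and the proof.

\section{Equations}\label{s:eq}

We consider steady irrotational flow in $\RR^{1+d}$, $d\geq1$, with points $\vx=(x,\vx')$, for a polytropic gas with $\gamma\in{]1,\infty[}$. Units are chosen so that the upstream velocity is $\ve=(1,0,\dots,0)$ and the density is $\dens=c^{2/(\gamma-1)}$, where $c$ is the speed of sound. Let $M_i$ be the upstream Mach number. The velocity is $\vu=\nabla\varphi$, and the Bernoulli relation and the continuity equation are
\begin{equation}\label{eq:pde}
c^2=M_i^{-2}+\tfrac{\gamma-1}2(1-|\vu|^2),\qquad \Div(\dens\nabla\varphi)=0 .
\end{equation}
Differentiation gives
\begin{equation}\label{eq:A}
\frac{\partial(\dens\vu)}{\partial\vu}=\dens\mathbf A,\qquad \mathbf A=\mathbf I-c^{-2}\vu\vu^T .
\end{equation}
So \eqref{eq:pde} is elliptic where the Mach number $M=|\vu|/c$ is below $1$ and hyperbolic where it is above. Our small parameters are
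\[
\eps:=\dens_i=M_i^{-2/(\gamma-1)},\qquad \eps':=M_i^{-2},\qquad \delta:=\eps+\eps'\leq2\eps^{\min\{1,\gamma-1\}} .
\]

\section{Shocks and solid boundaries}

The body is $\{x\geq F(\vx')\}$ for some $F\in C^\infty(\RR^d)$. We denote the points of the wall by $(F(y),y)$ and set
\[
p=|\nabla F|,\qquad m=(1+p^2)^{-1/2},\qquad \vnu=m(-1,\nabla F),\qquad p_*=\sqrt{\tfrac{\gamma-1}2} .
\]
So $\vnu$ is the unit normal pointing into the gas. We assume the following.
\begin{itemize}
\item[(W1)] The only critical point of $F$ is $y=0$, where $F=0$ and $\nabla^2F$ is positive definite.
\item[(W2)] $\nabla F\cdot\nabla^2F\,\nabla F>0$ wherever $p=p_*$.
\item[(W3)] There are $\kappa>0$ with $\kappa\neq p_*$, and $\sigma\in{]0,1[}$, so that for every $j\geq0$
\[
|\nabla^j(F-\kappa|y|)|\leq C_j|y|^{1-\sigma-j}\qquad(|y|\geq1).
\]
For $d=1$, $\kappa$ may have different values on the two sides $y>0$ and $y<0$.
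\end{itemize}
Thus the body is asymptotic to a wedge or circular cone of half-angle $\operatorname{arccot}\kappa$. If $F$ is convex with minimum $F(0)=0$, then (W1) and (W2) hold as soon as $\nabla^2F>0$ on $\{p\leq p_*\}$. Convexity is not required, however.

\begin{definition}
A \emph{bow shock flow} consists of a shock $S=\{x=F_S(\vx')\}$ with $F_S<F$, and a $C^2$ solution $\varphi$ of \eqref{eq:pde} on the closure of $\Omega=\{F_S<x<F\}$. It must satisfy the slip condition $\vu\cdot\vnu=0$ on the wall, and
\begin{equation}\label{eq:shock}
\varphi=x,\qquad(\dens\vu-\eps\ve)\cdot\bm n=0,\qquad\dens>\eps\qquad\text{on $S$,}
\end{equation}
where $\bm n$ is a normal to $S$. Ahead of $S$ the flow is uniform, with potential $x$.
\end{definition}

\section{Thin layers}\label{s:thin}

By (W1) and (W3), $F\geq0$ and the function
\[
r:=1+F(y)
\]
is comparable to $1+|y|$. Since $|\nabla\vnu|\leq C/r$, the normal coordinates
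\[
\vx=(F(y),y)+z\vnu(y),\qquad x=F-mz,
\]
are valid for $0\leq z\leq z_0r$ with some $z_0>0$. We describe shock and potential together by one function on the slab $D=\RR^d\times[0,1]$, with points $(y,Z)$.

\begin{definition}
A flow has \emph{layer function} $H$ if $(ZH)_Z>0$ and $\overline\Omega$ and $\varphi$ are parametrized over $D$ by
\begin{equation}\label{eq:layer}
z=Zh,\qquad\varphi=F(y)-m(y)h,\qquad\text{where}\quad h=\eps\,r\,H(y,Z).
\end{equation}
\end{definition}

The wall is $Z=0$. The shock is $Z=1$, where $\varphi=x$ holds automatically, and $h(y,1)$ is its distance from the wall. This is a partial hodograph transformation, in the spirit of \cite{MT}. It applies to any flow in which the shock is a normal graph over the wall and $|\varphi_z|<m$, because then $Z=mz/(F-\varphi)$ is strictly increasing in $z$.

Let $\partial$ stand for any of $r\partial_{y_1},\dots,r\partial_{y_d},\partial_Z$, and put
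\[
|f|_j=\sum_{i\leq j}\sup_D|\partial^if| .
\]
Let $\cC_0$ and $\cC_\sigma$ be the spaces of smooth functions for which all $|f|_j$, respectively all $|r^\sigma f|_j$, are finite. By (W3), $\nabla F$, $r\nabla^2F$, $r^2\nabla^3F$ belong to $\cC_0$. For $|y|\geq1$ they differ by elements of $\cC_\sigma$ from their values for the sharp cone $F=r=\kappa|y|$.

In the formal limit $M_i\to\infty$ the shock removes the normal part of the velocity. This leaves
\[
\vu_0=\ve+m\vnu,\qquad|\vu_0|=mp,\qquad c_0=p_*m,\qquad\dens_0=c_0^{2/(\gamma-1)},\qquad M_0=p/p_* .
\]
Balancing the mass in the layer gives the equation
\begin{equation}\label{eq:H0}
\cT H_0=1,\qquad\cT f:=\Div(r\dens_0mf\,\nabla F),
\end{equation}
for a limit layer function $H_0(y)$. Proposition \ref{p:transport} shows that \eqref{eq:H0} has exactly one smooth solution.

\section{Main theorems}\label{s:main}

\begin{theorem}\label{t:exist}
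Let $d\geq1$ and $\gamma>1$, and let $F$ satisfy (W1)--(W3). Fix an integer $\ell\geq7$ and $s\in{]0,\sigma[}$. For all sufficiently large $M_i$ there is a bow shock flow of class $C^\ell$, with layer function $H$, having the following properties.

(i) $|H-H_0|_\ell\leq C\delta$ and $|\vu-\vu_0|_{\ell-1}\leq C\delta$, with $C$ independent of $M_i$. In particular the standoff distance at the nose is
\begin{equation}\label{eq:standoff}
h(0,1)=\frac{1+O(\delta)}{\Delta F(0)}\Big(\frac2{(\gamma-1)M_i^2}\Big)^{1/(\gamma-1)} .
\end{equation}

(ii) If $\kappa<p_*$, the flow in $\Omega$ is uniformly subsonic. If $\kappa>p_*$, the sonic set is a compact $C^{\ell-1}$ hypersurface, diffeomorphic to $\mathbb S^{d-1}\times[0,1]$, that joins the wall to the shock within distance $O(\delta)$ of $\{p=p_*\}$. The flow is subsonic inside it and supersonic outside, and $\vu\cdot\nabla M>0$ on it. For $d=1$ this alternative applies to each side separately.

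(iii) As $y\to\infty$, $\partial^j(H-H^c)=O(r^{-s})$ for $j\leq\ell$, where $H^c(Z)$ is the layer function of a conical flow past the sharp body $\{x\geq\kappa|\vx'|\}$. For $d=1$ this is the constant state behind the weak-type oblique shock.
\end{theorem}

A \emph{cap} is a set $\{F\leq F_1\}$ of the wall such that $p>p_*$ on its rim $\{F=F_1\}$.

\begin{theorem}\label{t:unique}
Let $F$ satisfy (W1)--(W3), and let $L>1$. For all sufficiently large $M_i$ there is at most one bow shock flow that has a layer function with
\begin{equation}\label{eq:class}
|H|_7\leq L,\qquad(ZH)_Z\geq1/L,\qquad\dens\geq1/L .
\end{equation}
The same holds for flows that are defined only over a given cap. No condition is imposed at infinity or over the rim.
\end{theorem}

The flows of Theorem \ref{t:exist} satisfy \eqref{eq:class} for some $L$ independent of $M_i$.

\begin{theorem}\label{t:bounded}
Consider a bounded convex body with smooth boundary and positive principal curvatures. Let $\Sigma$ be a compact subset of its windward side $\{\vnu\cdot\ve<0\}$, and let $\ell\geq7$. For all sufficiently large $M_i$ there is a $C^\ell$ flow with a detached shock in a layer over a neighbourhood of $\Sigma$. It has property (i) of Theorem \ref{t:exist}, and the layer contains an entire sonic surface as in (ii) together with the subsonic region it encloses.
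\end{theorem}

\begin{remark}
For a circle or sphere of radius $R_0$ we have $\Delta F(0)=d/R_0$ in \eqref{eq:standoff}, and the angular distance of the sonic surface from the nose tends to $\arctan p_*$. Every compact subset of the windward side lies in a cap, so Theorem \ref{t:unique} applies as well.
\end{remark}

\begin{remark}
If $d=1$ and $F$ is also even, convex and linear on each side near infinity, then \cite{BX} provides strong-type flows past the same wedge at large Mach number. So uniqueness requires some restriction such as \eqref{eq:class}.
\end{remark}

\begin{remark}
The results have limits. The threshold for $M_i$ depends on the body and on $\ell$. The borderline slope $\kappa=p_*$ is excluded, and Theorem \ref{t:bounded} says nothing about the lee side or the wake. The model is irrotational flow, as in \cite{BX,E,HQ}; for strong shocks it is not a close approximation to the full Euler equations.
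\end{remark}

Approximate solutions of every order can be found by solving transport equations like \eqref{eq:H0} (sections \ref{s:slab}--\ref{s:approx}). They need no data, because the stagnation point is a source of the field $\nabla F$.

The real obstacle is to correct them to exact solutions. The linearized problem (section \ref{s:lin}) has mixed type on an unbounded domain that collapses as $\eps\to0$. Its oblique condition at the shock has a tangential part that vanishes near the nose. The key observation is that thinness helps: the shock condition acts as a damping term of order $1$, while the interior terms have order $\eps$. This allows a single multiplier to cover the stagnation point, the sonic surface and the far field (sections \ref{s:mult} and \ref{s:energy}).

The use of multipliers for mixed equations goes back to Friedrichs \cite{F}. The favourable sign of the acceleration at a sonic surface is known from nozzle flow \cite{K,WX}. We build the higher derivatives into the test function, much as in \cite{Ka}, so that Lions' lemma gives regular solutions directly (section \ref{s:linex}). A Nash--Moser iteration \cite{Mo} completes the proof (section \ref{s:exist}). As in \cite{TZ}, the high order of the approximation compensates for lost powers of $\eps$.

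Below, $C$ denotes constants that may depend on $F$, $\gamma$ and the fixed indices, but not on $M_i$ or on the parameter $\lambda$ introduced later.

\section{Equations in the slab}\label{s:slab}

In the coordinates $(y,z)$ the Euclidean metric is $dz^2+g$. Here $g$ is a smooth matrix function of $\nabla F$ and $z\nabla^2F$. On the wall
\[
g^{-1}=\mathbf I-m^2\nabla F\nabla F^T,\qquad\sqrt g:=\sqrt{\det g}=1/m .
\]
By \eqref{eq:layer} the derivatives of $\varphi$ in these coordinates are
\begin{equation}\label{eq:vel}
\varphi_z=-\frac{mH_Z}{(ZH)_Z},\qquad\nabla_y\varphi=\nabla F-\nabla(mh)-Z\varphi_z\nabla h .
\end{equation}
On functions of $(y,Z)$, $\nabla$ and $\Div$ always refer to $y$ at fixed $Z$. The flux $\dens\vu-\eps\ve$ has the coordinate densities
\[
J^y=\sqrt g\,g^{-1}(\dens\nabla_y\varphi-\eps\nabla_yx),\qquad J^z=\sqrt g\,(\dens\varphi_z+\eps m).
\]
They are smooth functions of $Z,\eps,\eps',H,\partial H,\nabla F,r\nabla^2F$, also at $\eps=\eps'=0$, as long as $\dens$ and $(ZH)_Z$ are positive. Put
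\[
I^y=r(ZH)_ZJ^y,\qquad I^Z=J^z-Z\nabla h\cdot J^y .
\]
Then
\begin{equation}\label{eq:piola}
\eps\Div I^y+\partial_ZI^Z=(Zh)_Z\Div_{y,z}J .
\end{equation}
The continuity equation says that \eqref{eq:piola} vanishes. The slip condition is $I^Z=\eps$ at $Z=0$, and the second condition in \eqref{eq:shock} is $I^Z=0$ at $Z=1$. Together these three are equivalent to $\cN(H)=0$, where $\cN=(\cN_1,\cN_2)$ is given by
\begin{equation}\label{eq:N}
\cN_1=I^Z-\eps+\eps\int_0^Z\Div I^y\,dZ',\qquad\cN_2=\int_0^1\Div I^y\,dZ-1 .
\end{equation}
Every term of $\cN_1$ except $\sqrt g\,\dens\varphi_z$ has a factor $\eps$. So
\begin{equation}\label{eq:G}
\cN_1(H)=-\Gamma(H)\big(H_Z-\eps\,\cG(H)\big),\qquad\Gamma=\frac{\sqrt g\,\dens m}{(ZH)_Z} .
\end{equation}
On sets where $|H|_{j+2}$, $1/\dens$ and $1/(ZH)_Z$ are bounded, the operator $\cG$ is bounded and locally Lipschitz from $|\cdot|_{j+2}$ to $|\cdot|_j$, uniformly for small $\delta$.

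At $\eps=\eps'=0$ we have $J^y=\dens m\nabla F$. Moreover $\dens$ is then an even function of $\varphi_z$, equal to $\dens_0$ at $\varphi_z=0$. Hence $\cN(H_0)=0$ in this limit, and the derivative there is
\begin{equation}\label{eq:L0}
\cN_0'v=\big(-\dens_0H_0^{-1}v_Z,\ \cT v(\cdot,1)\big).
\end{equation}

\section{Transport along the wall}

Let $Y_l$ run through the vector fields
\[
\partial_{y_i},\qquad y\cdot\nabla,\qquad y_i\partial_{y_j}-y_j\partial_{y_i}\quad(i<j).
\]
They satisfy
\begin{equation}\label{eq:Ysum}
\sum_l(Y_lf)(Y_l\tilde f)=(1+|y|^2)\,\nabla f\cdot\nabla\tilde f .
\end{equation}
Hence the $Y_l$ and the $r\partial_{y_i}$ are linear combinations of each other with coefficients in $\cC_0$. For a word $\alpha=(l_1,\dots,l_k)$ we write $Y^\alpha=Y_{l_1}\cdots Y_{l_k}$ and $|\alpha|=k$.

We write vector fields on $\RR^d$ as $X=r\hat X\cdot\nabla$ and measure them by $\hat X$. The most important one is
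\[
V_0=r\nabla F\cdot\nabla .
\]
The reason for our choice of $Y_l$ is this. If a function, vector field or quadratic form agrees near infinity, up to $\cC_\sigma$, with one that is invariant under rotations and dilations, then its Lie derivatives along the $Y_l$ are in $\cC_\sigma$. For example $V_0$ agrees with $\kappa^2y\cdot\nabla$, so $[Y_l,V_0]\in\cC_\sigma$.

Fix a smooth cutoff $\theta_\infty(y)$ that is $0$ near the origin and $1$ for $|y|\geq1$. Let $H_\infty$ be the value of $(d\kappa^2\dens_0m)^{-1}$ at $p=\kappa$.

\begin{proposition}\label{p:transport}
Let $j\geq1$ and $\sigma'\in\{0,\sigma\}$. If $|r^{\sigma'}\tilde f|_j<\infty$, then $\cT f=\tilde f$ has exactly one $C^1$ solution, and
\[
|r^{\sigma'}f|_j\leq C|r^{\sigma'}\tilde f|_j .
\]
The same holds on a cap. The function $H_0=\cT^{-1}1$ has a positive lower bound, and $H_0-\theta_\infty H_\infty\in\cC_\sigma$.
\end{proposition}

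\begin{proof}
1. Let $\Phi_t$ be the flow of $\nabla F$. By (W1), as $t\to-\infty$ the map $\Phi_t$ and all its derivatives tend to zero exponentially, locally uniformly in $y$. The function $\Theta=r\dens_0mf$ must solve $\nabla F\cdot\nabla\Theta+\Theta\Delta F=\tilde f$. Since $\Delta F(0)>0$, the only solution is
\begin{equation}\label{eq:Theta}
\Theta(y)=\int_{-\infty}^0\tilde f(\Phi_ty)\exp\Big(-\int_t^0\Delta F(\Phi_{t'}y)\,dt'\Big)dt .
\end{equation}
We may differentiate $j$ times under the integral, which gives the estimate on each set $\{r\leq r_0\}$. These sets are preserved by the backward flow, so the claim for caps follows.

2. The equation can also be written as $V_0f+q_1f=\tilde f/(\dens_0m)$. At infinity $q_1\to d\kappa^2$ and $V_0\log r=p^2\to\kappa^2$, while $Y_lq_1$ and $[Y_l,V_0]$ are in $\cC_\sigma$. So the vector $U=(r^{\sigma'}Y^\alpha f)_{|\alpha|\leq j}$ satisfies
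\[
V_0U+\big((d-\sigma')\kappa^2+o(1)\big)U=O(|r^{\sigma'}\tilde f|_j),
\]
where $o(1)$ is a matrix that tends to zero at infinity. Since $d>\sigma'$, integration along the trajectories leaving $\{r=r_0\}$, for large $r_0$, bounds $U$.

3. $H_0$ is positive by \eqref{eq:Theta}. Finally $\cT(\theta_\infty H_\infty)-1\in\cC_\sigma$, so $H_0-\theta_\infty H_\infty\in\cC_\sigma$.
\end{proof}

\section{Approximate solutions}\label{s:approx}

In this section $\eps$ and $\eps'$ are independent parameters. An estimate ``in $\cC_\sigma$'' or ``in $\cC_0$'' refers to each seminorm of that space.

\begin{proposition}\label{p:cone}
For any $\kappa>0$ and small $\delta$, the sharp cone $F=r=\kappa|y|$ has a flow with smooth layer function $H^c(Z)$. It depends smoothly on $(\eps,\eps')$ and equals $H_\infty$ at $(0,0)$. For $d=1$ it is the constant state behind the weak-type oblique shock.
\end{proposition}

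\begin{proof}
By invariance under rotations and dilations, $\cN$ maps functions of $Z$ to functions of $Z$. On such functions $\Div$ acts only on explicit factors. So $\cN$ is a smooth map from $C^1[0,1]$ to $C^0[0,1]\times\RR$, with parameters $\eps,\eps'$. Its derivative \eqref{eq:L0} at $H_\infty$ is
\[
v\mapsto H_\infty^{-1}\big(-\dens_0v_Z,\ v(1)\big),
\]
an isomorphism. The implicit function theorem gives $H^c$, and \eqref{eq:G} gives smoothness in $Z$.

Let $d=1$. For a conical flow \eqref{eq:pde} reduces to $(1-u_t^2/c^2)\varphi_{tt}=0$, where $t$ is the Cartesian direction normal to the ray. Here $u_t$ is small, so the velocity is constant. The inclination of the shock tends to the wedge angle as $\delta\to0$. Applying this also to a wedge with a larger angle, we find a steeper shock with a larger turning angle. That is impossible starting from a strong-type or critical shock, since from there on the turning angle decreases as the shock steepens \cite[section 4]{E}.
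\end{proof}

\begin{proposition}\label{p:approx}
For every $n\geq1$ and small $\delta$ there is $H^{(n)}\in\cC_0$ with
\[
H^{(n)}-H_0=O(\delta)\ \text{ in }\cC_0,\qquad H^{(n)}-\theta_\infty H^c\in\cC_\sigma,\qquad\cN(H^{(n)})=O(\delta^n)\ \text{ in }\cC_\sigma .
\]
\end{proposition}

\begin{proof}
Take $H^{(1)}=H_0+\theta_\infty(H^c-H_\infty)$. For $|y|\geq1$, the expression $\cN(H^{(1)})$ arises from the vanishing expression for the sharp cone by changing its arguments by elements of $\cC_\sigma$. So it is a smooth function of $(\eps,\eps')$ with values in $\cC_\sigma$. It vanishes at $(0,0)$, hence it is $O(\delta)$.

By \eqref{eq:L0} and Proposition \ref{p:transport}, $\cN_0'$ has a continuous inverse on $\cC_\sigma$. Put $v=-(\cN_0')^{-1}\cN(H^{(n)})$ and $H^{(n+1)}=H^{(n)}+v$. Then $v=O(\delta^n)$ in $\cC_\sigma$, and
\[
\cN(H^{(n+1)})=\int_0^1\big(\cN'(H^{(n)}+tv)-\cN_0'\big)v\,dt .
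\]
The coefficients of the operator in parentheses are $O(\delta)$ in $\cC_0$, so this is $O(\delta^{n+1})$ in $\cC_\sigma$.
\end{proof}

\section{Linearization}\label{s:lin}

For a pair $f=(f_1(y,Z),f_2(y))$ and a test function $\zeta$ on $D$, which need not vanish at $Z=0,1$, set
\[
\langle f,\zeta\rangle=\int_Df_1\zeta_Z\,dy\,dZ-\eps\int_{\RR^d}f_2\,\zeta(y,1)\,dy .
\]
Since $\zeta_Z$ and $\zeta(\cdot,1)$ can be chosen independently, this pairing determines $f$. Integration by parts in \eqref{eq:N} gives
\begin{equation}\label{eq:weak}
\langle\cN(H),\zeta\rangle=\int_{0<z<h(y,1)}J\cdot\nabla_{y,z}\zeta\,dy\,dz+\eps\int\zeta(y,0)\,dy .
\end{equation}

We introduce
\[
\hn=(r\nabla,\ \eps^{-1}\partial_Z),\qquad d\fn=\dens_0r^{-1}dy,
\]
and consider bilinear forms
\begin{equation}\label{eq:B}
B(\phi,\zeta)=\eps\int_D\big(\ba(\hn\phi,\hn\zeta)+\phi\,\bb\cdot\hn\zeta\big)\,d\fn\,dZ-\int_{Z=1}\phi\,V\zeta\,d\fn .
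\end{equation}
Here $\ba(y,Z)$ is a symmetric form on $\RR^{d+1}$, $\bb(y,Z)$ is a vector, and $V$ is a vector field on $\RR^d$. We abbreviate $\ba(\xi)=\ba(\xi,\xi)$.

Write $\xi=(\xi',\xi_Z)$, and split $\xi'$ into its component $\xi_\parallel$ along $\nabla F$ and the perpendicular part $\xi_\perp$. The limit form is
\begin{equation}\label{eq:a0}
\ba_0(\xi)=\frac{H_0}m\Big(K\xi_\parallel^2+|\xi_\perp|^2+H_0^{-2}\xi_Z^2\Big),\qquad K=m^2\Big(1-\frac{p^2}{p_*^2}\Big).
\end{equation}
It is smooth at $y=0$, since $K=1-(1+p_*^{-2})m^2p^2$.

\begin{proposition}\label{p:lin}
Let $\tau=H/(ZH)_Z$ and $\phi=-\eps rm\tau v$. Then $\langle\cN'(H)v,\zeta\rangle=B(\phi,\zeta)$, where
\begin{equation}\label{eq:coeff}
\bb=-\Big(0,\ \frac{Z\,\partial_Z\cN_1(H)}{\eps\dens_0mH}\Big),\qquad\hat V=\frac{J^y}{\dens_0m\tau}\Big|_{Z=1} .
\end{equation}
The coefficients of $\ba$ and $\hat V$ are smooth functions of $Z,\eps,\eps',H,\partial H,\nabla F,r\nabla^2F$. For $\eps=\eps'=0$ and $H=H_0$ we have $\ba=\ba_0$ and $V=V_0$.
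\end{proposition}

\begin{proof}
We vary \eqref{eq:weak} with $\dot h=\eps rv$, keeping $\zeta$ fixed as a function of $(y,Z)$. At fixed $(y,z)$ the variation of $\zeta$ is $-Z\dot h\zeta_z$. By \eqref{eq:vel} the variation of $\varphi$ is
\[
-m\dot h-Z\dot h\varphi_z=-m\tau\dot h=\phi ;
\]
this is Alinhac's good unknown \cite{A}. By \eqref{eq:A} the variation of \eqref{eq:weak} is
\[
\int_\Omega\dens\nabla\phi\cdot\mathbf A\nabla\zeta\,d\vx-\int J\cdot\nabla_{y,z}(Z\dot h\zeta_z)\,dy\,dz+\int_{Z=1}\dot h\,J\cdot\nabla_{y,z}\zeta\,dy .
\]
Integrate the second term by parts. There is no contribution from the wall, where $Z=0$. The last two terms become
\[
\int(\Div_{y,z}J)\,Z\dot h\zeta_z\,dy\,dz+\int_{Z=1}\dot h\,J^y\cdot(\nabla_y\zeta+\zeta_z\nabla h)\,dy .
\]
The last parenthesis is the gradient of $\zeta(y,1)$. Together with \eqref{eq:piola} this gives \eqref{eq:coeff}.

The first term defines $\ba$. To transform it we use $d\vx=\eps r(ZH)_Z\sqrt g\,dy\,dZ$ and
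\[
r\partial_z=\frac{\eps^{-1}\partial_Z}{(ZH)_Z},\qquad r\nabla_y=r\nabla-Z\nabla h\;r\partial_z,
\]
where $\nabla h$ has a factor $\eps$. In the limit $\vu\cdot\nabla=m^2\nabla F\cdot\nabla_y$ and $c^2=p_*^2m^2$. So the tangential part of $\mathbf A$ is $\mathbf I-(1+p_*^{-2})m^2\nabla F\nabla F^T$, which gives \eqref{eq:a0}. The limit $J^y=\dens_0m\nabla F$ gives $V_0$.
\end{proof}

\begin{definition}
A form \eqref{eq:B} is \emph{$\eta$-close} if $\eps\leq\eta$ and
\[
|\ba-\ba_0|_1+|\bb|_1+|\hat V-\hat V_0|_2\leq\eta .
\]
\end{definition}

\section{The multiplier}\label{s:mult}

For a vector field $X$ on $\RR^d$, the Lie derivative $\Lie_X\ba$ is the symmetric form defined by
\begin{equation}\label{eq:Lie}
X\big[\ba(\hn\phi,\hn\psi)\big]=(\Lie_X\ba)(\hn\phi,\hn\psi)+\ba(\hn X\phi,\hn\psi)+\ba(\hn\phi,\hn X\psi).
\end{equation}
It involves no negative powers of $\eps$, because $X$ commutes with $\partial_Z$. Let
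\[
q_0=\Div_\fn V_0=\frac r{\dens_0}\Div(\dens_0\nabla F),\qquad\omega=\tfrac12(p^2+p_*^2K)=\tfrac12m^2(p^4+p_*^2).
\]
Then $q_0(0)=\Delta F(0)>0$, $q_0\to(d-1)\kappa^2$ at infinity, and $\omega$ has a positive lower bound.

Given a smooth positive nonincreasing function $\beta(r)$, define
\[
w=\exp\Big(-\int_1^r\beta(t)\frac{dt}t\Big),\qquad d\mu=w\,d\fn,\qquad\chi=\tfrac12q_0+\beta\omega .
\]
The multiplier for a form \eqref{eq:B} is
\[
\cM\psi=w\,(V\psi+\chi\psi).
\]
With $\xi_0:=\hn\log r=(\nabla F,0)$ we have
\begin{equation}\label{eq:w}
\hn\log w=-\beta\xi_0,\qquad\Div_\mu V_0=q_0-\beta p^2,\qquad\chi-\tfrac12\Div_\mu V_0=\beta(\omega+\tfrac12p^2).
\end{equation}

Three expressions will appear in the energy estimates. The first is
\begin{equation}\label{eq:Q}
Q(\xi):=(\chi-\tfrac12\Div_\mu V_0)\,\ba_0(\xi)-\beta\,\ba_0(\xi_0,\xi)\,\nabla F\cdot\xi'-\tfrac12(\Lie_{V_0}\ba_0)(\xi).
\end{equation}
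By \eqref{eq:a0} and \eqref{eq:w}, $Q=\beta P-\frac12\Lie_{V_0}\ba_0$ with
\begin{equation}\label{eq:P}
P(\xi)=\frac{H_0}m\Big(\tfrac12p_*^2K^2\xi_\parallel^2+(\omega+\tfrac12p^2)\big(|\xi_\perp|^2+H_0^{-2}\xi_Z^2\big)\Big).
\end{equation}
The square on $K$ is the purpose of the choice of $\omega$: it makes $P$ nonnegative on both sides of the sonic set.

The second is a quadratic form on the $(d+1)\times d$ matrices $\Xi$ whose upper $d\times d$ block is symmetric. Writing $\Xi_X=\Xi\hat X$, it is
\[
Q_k(\Xi):=\sum_l\Big(Q(\Xi_{Y_l})-k(\Lie_{Y_l}\ba_0)(\Xi_{V_0},\Xi_{Y_l})-k\,\ba_0(\Xi_{[Y_l,V_0]},\Xi_{Y_l})\Big).
\]
The third is the function $R:=q_0\chi-\frac12\Div_\mu\big((q_0+\chi)V_0\big)$. Expanding,
\begin{equation}\label{eq:R}
2R=\beta^2\omega p^2+\beta\big(\omega q_0+\tfrac32p^2q_0-V_0\omega\big)-\tfrac12q_0^2-\tfrac32V_0q_0-\omega V_0\beta .
\end{equation}

\begin{proposition}\label{p:mult}
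Let $k\geq0$ and $\beta_\infty>d-1$. We can choose $\beta$, equal to $\beta_\infty$ for large $r$, and $c_1>0$, so that everywhere
\[
Q(\xi)\geq c_1|\xi|^2,\qquad Q_k(\Xi)\geq c_1|\Xi|^2,\qquad R\geq c_1,\qquad q_0+\chi\geq c_1 .
\]
\end{proposition}

\begin{proof}
1. Near infinity $P$ is uniformly positive definite, because $\kappa\neq p_*$. The quantities $\Lie_{V_0}\ba_0$, $\Lie_{Y_l}\ba_0$, $[Y_l,V_0]$, $V_0\omega$ and $V_0q_0$ tend to zero. In \eqref{eq:R} we have $-\omega V_0\beta\geq0$, and for $\beta\geq\beta_\infty$
\[
\tfrac32\beta p^2q_0-\tfrac12q_0^2=(d-1)\kappa^4\big(\tfrac32\beta-\tfrac12(d-1)\big)+o(\beta)\geq o(\beta).
\]
So there is $r_0$ such that the four inequalities hold uniformly on $\{r\geq r_0\}$, for \emph{every} nonincreasing $\beta\geq\beta_\infty$. It remains to show that they hold on the compact set $\{r\leq r_0\}$ if $\beta$ is a large constant there.

2. This is clear for $q_0+\chi$. In \eqref{eq:R} the coefficient of $\beta$ is positive near $y=0$, where it equals $\omega\Delta F(0)$. The coefficient of $\beta^2$ is nonnegative, and positive for $y\neq0$. So $R>0$ for large $\beta$.

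3. By compactness, $Q$ is positive definite for large $\beta$ provided $-\Lie_{V_0}\ba_0$ is positive on the nonzero null vectors of $P$. By \eqref{eq:P} these occur only where $p=p_*$, and they are the multiples of $\xi_0$. At such a point $\ba_0(\xi_0,\cdot)=0$. So \eqref{eq:Lie} with $\phi=\psi=\log r$ gives, for any $X$,
\begin{equation}\label{eq:null}
(\Lie_X\ba_0)(\xi_0)=X\Big(\frac{H_0p^2}mK\Big)=\frac{H_0p^2}m\,XK .
\end{equation}
By (W2), at the same point,
\begin{equation}\label{eq:accel}
\nabla F\cdot\nabla K=-2m^2p_*^{-2}\,\nabla F\cdot\nabla^2F\,\nabla F<0 .
\end{equation}
Hence $(\Lie_{V_0}\ba_0)(\xi_0)<0$, as needed.

4. Similarly, it suffices to show that the part of $Q_k$ without the factor $\beta$ is positive when $\Xi\neq0$ and $\sum_lP(\Xi_{Y_l})=0$. In that case $p=p_*$ and the range of $\Xi$ is $\RR\xi_0$. The upper block is symmetric, so up to a factor $\Xi=\xi_0\nabla F^T$. This means $\Xi_X=(X\log r)\,\xi_0$.

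The first terms of $Q_k$ have positive sum by step 3. The third terms vanish because $\ba_0(\xi_0,\cdot)=0$. By \eqref{eq:null} and \eqref{eq:Ysum} the second terms add up to
\[
-kp^2\,\frac{H_0p^2}m\sum_l(Y_l\log r)(Y_lK)=-k\,\frac{H_0p^4}m\,\frac{1+|y|^2}r\,\nabla F\cdot\nabla K,
\]
which is nonnegative by \eqref{eq:accel}.
\end{proof}

\section{Energy estimates}\label{s:energy}

Fix $k$, $\beta_\infty$ and $\beta$ as in Proposition \ref{p:mult}. Let $\|\cdot\|_D$ be the norm of $L^2(d\mu\,dZ)$, and $\|\cdot\|_S$ the $L^2(d\mu)$ norm of the trace on $Z=1$. Put
\[
N_j(\phi)^2=\sum_{|\alpha|\leq j}\big(\|Y^\alpha\phi\|_D^2+\|\hn Y^\alpha\phi\|_D^2\big),\qquad T_j(\phi)^2=\sum_{|\alpha|\leq j}\|Y^\alpha\phi\|_S^2 .
\]

On balls of radius $r/C$ all our weights vary by bounded factors. So the usual density, interpolation, embedding, product and elliptic estimates, as well as smoothing operators, carry over to our weighted spaces by rescaling and a partition of unity. In particular there are no terms at infinity when we integrate by parts. In this section we integrate by parts only in $y$. We also use the elementary inequalities
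\begin{equation}\label{eq:poinc}
\|\phi\|_D\leq\|\phi\|_S+\eps\|\hn\phi\|_D,\qquad\|\phi\|_S^2\leq\|\phi\|_D^2+2\eps\|\phi\|_D\|\hn\phi\|_D .
\end{equation}

Define $E(\phi,\psi):=B(\phi,\cM\psi)$. With $q=\Div_\fn V$, the part of $E$ on the shock is
\begin{equation}\label{eq:ES}
\int_{Z=1}(V\phi+q\phi)(V\psi+\chi\psi)\,d\mu .
\end{equation}

\begin{proposition}\label{p:basic}
Let $B$ be $\eta$-close with $\eta$ sufficiently small. If $N_1(\phi)<\infty$, then
\begin{equation}\label{eq:basic}
E(\phi,\phi)\geq\eps\int_D\big(Q(\hn\phi)-C\sqrt\eta\,|\hn\phi|^2\big)\,d\mu\,dZ+\|V\phi\|_S^2+\tfrac12c_1\|\phi\|_S^2 .
\end{equation}
In particular $E(\phi,\phi)\geq\eps N_0(\phi)^2/C$.
\end{proposition}

\begin{proof}
Write $2\phi V\phi=V(\phi^2)$ and integrate by parts. Then \eqref{eq:ES} with $\psi=\phi$ becomes
\[
\int_{Z=1}\big((V\phi)^2+(R+O(\eta))\phi^2\big)\,d\mu .
\]
In the interior let $\xi=\hn\phi$. By \eqref{eq:w} and \eqref{eq:Lie},
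\[
w^{-1}\ba(\xi,\hn\cM\phi)=\tfrac12V[\ba(\xi)]-\tfrac12(\Lie_V\ba)(\xi)+\chi\,\ba(\xi)-\beta\,\ba(\xi_0,\xi)V\phi+O(|\phi||\xi|).
\]
We integrate the first term by parts and replace $\ba,V$ by $\ba_0,V_0$. By \eqref{eq:Q} the result is $Q(\xi)+O(\eta|\xi|^2+|\phi||\xi|)$. In the term with $\bb$, the only part with second derivatives is $\phi\,\bb\cdot V\hn\phi$. After moving $V$ by parts, the whole term is $O(\eta)(|\xi|^2+\phi^2)$.

By \eqref{eq:poinc} and $\eps\leq\eta$, the total interior error is at most
\[
C\eps\big(\eta\|\xi\|_D^2+\|\phi\|_D\|\xi\|_D+\|\phi\|_D^2\big)\leq C\sqrt\eta\,\big(\eps\|\xi\|_D^2+\|\phi\|_S^2\big).
\]
Since $R\geq c_1$, this proves \eqref{eq:basic}. The last claim follows from $Q(\xi)\geq c_1|\xi|^2$ and \eqref{eq:poinc}.
\end{proof}

For higher derivatives let $k\geq3$ and $\lambda\geq1/\eps$. With $*$ denoting adjoints in $L^2(d\mu)$, put
\[
\Lambda=\lambda^{2k}+\sum_{|\alpha|=k}(Y^\alpha)^*Y^\alpha,\qquad N(\phi)^2=N_k(\phi)^2+\lambda^{2k}N_0(\phi)^2 .
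\]

\begin{proposition}\label{p:high}
Let $B$ be $\eta$-close, with coefficients in $\cC_0$ that satisfy
\begin{equation}\label{eq:tame}
|\ba|_{4+j}+|\bb|_{4+j}+|\hat V|_{4+j}\leq C_0\lambda^j\qquad(0\leq j\leq k).
\end{equation}
If $\eta$ is sufficiently small, depending on $C_0$ but not on $\lambda$, then
\[
E(\phi,\Lambda\phi)\geq\eps N(\phi)^2/C
\]
for all $\phi$ with all $N_j(\phi)$ finite.
\end{proposition}

\begin{proof}
1. Write $N,N_j,T_j$ for the norms of $\phi$. Interpolation in $y$ gives the first of the inequalities
\begin{equation}\label{eq:interp}
N_j\leq C\lambda^{j-k}N\quad(0\leq j\leq k),\qquad T_j^2\leq C\eps\lambda^{2(j-k)-1}N^2\quad(1\leq j\leq k).
\end{equation}
The second follows from the first and $\lambda^{-1}\leq\eps$, because $T_j^2\leq C(N_{j-1}^2+\eps N_{j-1}N_j)$ by \eqref{eq:poinc}. Call a term \emph{negligible} if it is bounded by $C\eps\lambda^{-1}N^2$. Examples are $\eps N_{k-1}N_k$ and $T_k^2$.

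2. The form $E(\phi,\psi)$ is a finite sum of terms
\begin{equation}\label{eq:type}
\eps\int_Da\,(D_1\phi)(X_1D_2\psi)\,d\mu\,dZ\qquad\text{and}\qquad\int_{Z=1}a\,(X_1\phi)(X_2\psi)\,d\mu .
\end{equation}
Here each $D_i$ is the identity or a component of $\hn$, and each $X_i$ is the identity or a component of $r\nabla$. Moving the derivative next to $\psi$ by parts bounds these terms by
\begin{equation}\label{eq:typebound}
C|a|_1\,\eps N_1(\phi)N_0(\psi)\qquad\text{and}\qquad C|a|_1\,T_2(\phi)T_0(\psi).
\end{equation}
Let $Y$ be one of the $Y_l$, so $Y^*=-Y-\Div_\mu Y$. For any form $E$ of type \eqref{eq:type},
\[
E_Y(\phi,\psi):=E(\phi,Y^*\psi)-E(Y\phi,\psi)
\]
is again of this type, with at most one more derivative on the coefficients. Iterating, we obtain the Leibniz rule
\begin{equation}\label{eq:leibniz}
E(\phi,(Y^\alpha)^*Y^\alpha\phi)=\sum E_{\alpha'}(Y^{\alpha''}\phi,Y^\alpha\phi).
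\end{equation}
The sum is over the ways of splitting the word $\alpha$ into complementary subwords $\alpha'$ and $\alpha''$, and $E_{\alpha'}$ is the form obtained by iterating $E\mapsto E_Y$ along $\alpha'$.

3. Let $j=|\alpha'|\geq2$. The coefficients of $E$ contain at most one derivative of $\ba,\bb,\hat V$. So by \eqref{eq:tame} those of $E_{\alpha'}$ satisfy $|a|_1\leq C\lambda^{j-2}$. By \eqref{eq:typebound} the corresponding term of \eqref{eq:leibniz} is at most
\[
C\lambda^{j-2}\big(\eps N_{k-j+1}N_k+T_{k-j+2}T_k\big),
\]
which is negligible by \eqref{eq:interp}.

4. Let $\alpha'$ be the single letter $l$, and put $Y=Y_l$ and $\Phi=Y^{\alpha''}\phi$. Reordering changes $Y^\alpha\phi$ into $Y\Phi$, up to derivatives of $\phi$ of order at most $k-1$. Their contribution is negligible by \eqref{eq:typebound}. By \eqref{eq:Lie} and \eqref{eq:ES}, the terms of $E_Y(\Phi,\psi)$ with the largest total number of derivatives are
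\begin{multline*}
\eps\int_D\Big((\Lie_Y\ba)(\hn\Phi,\hn V\psi)+\ba(\hn\Phi,\hn[Y,V]\psi)\Big)d\mu\,dZ\\
+\int_{Z=1}\Big(([Y,V]\Phi)(V\psi)+(V\Phi)([Y,V]\psi)\Big)d\mu .
\end{multline*}
They do not involve $\beta$, except through the measure. After at most one integration by parts, all other terms are bounded by $C\eps N_0(\Phi)N_0(\psi)+CT_1(\Phi)T_0(\psi)$. So they are negligible for $\psi=Y\Phi$.

Consider the integral over $Z=1$. In its second term we move $[Y,V]$ by parts and commute it with $V$. Recall that $[Y,V]$ is a combination of the $Y_l$. With $G^2:=\sum_{|\alpha|=k}\|VY^\alpha\phi\|_S^2$, both terms are then at most $CT_k(G+T_k)$. Their sum over all terms of \eqref{eq:leibniz} is at most $\frac12G^2$ plus a negligible amount.

In the integral over $D$ we move $V$ and $[Y,V]$ by parts. Up to negligible terms we obtain
\[
-\eps\int_D\Big((\Lie_Y\ba)(\hn V\Phi,\hn Y\Phi)+\ba(\hn[Y,V]\Phi,\hn Y\Phi)\Big)d\mu\,dZ .
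\]
Replacing $\ba,V$ by $\ba_0,V_0$ costs $C\eta\eps N_k^2$. In the sum of \eqref{eq:leibniz} over all $|\alpha|=k$, each pair $(l,\alpha'')$ occurs exactly $k$ times.

5. For the terms with empty $\alpha'$ we apply \eqref{eq:basic} to $Y^\alpha\phi$. This supplies $G^2$. For $\Phi=Y^{\alpha''}\phi$ with $|\alpha''|=k-1$, let $\Xi^{\alpha''}$ be the matrix with upper block $r^2\nabla^2\Phi$ and last row $\eps^{-1}r\nabla\Phi_Z$. Then
\[
\hn X\Phi=\Xi^{\alpha''}_X+O(|\hn\Phi|)
\]
for each of the vector fields $X$ above. Adding everything, we recognize the form $Q_k$:
\[
\sum_{|\alpha|=k}E(\phi,(Y^\alpha)^*Y^\alpha\phi)\geq\eps\sum_{|\alpha''|=k-1}\int_DQ_k(\Xi^{\alpha''})\,d\mu\,dZ-C\eps(\sqrt\eta+\lambda^{-1})N^2 .
\]
By Proposition \ref{p:mult} the first term on the right is at least $\eps N_k^2/C$, up to a negligible amount. By Proposition \ref{p:basic}, $\lambda^{2k}E(\phi,\phi)\geq\eps\lambda^{2k}N_0^2/C$. Since $\lambda^{-1}\leq\eta$, the claim follows for small $\eta$.
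\end{proof}

\section{Existence for the linear problem}\label{s:linex}

With $s$ from Theorem \ref{t:exist} define
\[
\|f\|_j^2=\sum_{i\leq j}\int_D|\partial^if|^2\,r^{2s-d}\,dy\,dZ,\qquad\|f\|_{j,\lambda}=\sum_{i\leq j}\lambda^{-i}\|f\|_i .
\]
These norms are finite on $\cC_\sigma$, and $|r^sf|_j\leq C\|f\|_{j+d+1}$. We choose
\[
\beta_\infty=d+1-2s>d-1 ,
\]
which makes $\|rf\|_D$ equivalent to $\|f\|_0$.

\begin{proposition}\label{p:linex}
Let $k\geq3$. Let $H^a=H^{(n)}$ be from Proposition \ref{p:approx}, with $n\min\{1,\gamma-1\}\geq2$, and let $M_i$ be sufficiently large. Assume $\lambda\geq1/\eps$, $H\in\cC_0$ and
\begin{equation}\label{eq:hyp}
|H-H^a|_{7+j}\leq\eps^2\lambda^j\qquad(0\leq j\leq k).
\end{equation}
Then for each pair $f$ with $\|f\|_{k+1}<\infty$ there is a solution of $\cN'(H)v=f$ with
\begin{equation}\label{eq:inverse}
\|v\|_{k,\lambda}\leq C\lambda^2\|f\|_{k+1,\lambda} .
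\end{equation}
\end{proposition}

\begin{proof}
1. By \eqref{eq:hyp}, $|H-H_0|_7\leq C\delta$ and $|\cN(H)|_{5+j}\leq C\eps^2\lambda^j$ for $0\leq j\leq k$. So the form $B$ of Proposition \ref{p:lin} is $C\delta$-close and satisfies \eqref{eq:tame}. Proposition \ref{p:high} applies.

2. Let $\psi$ have all $N_j(\psi)$ finite. With $f^*=(V+\chi)^*(rf/\dens_0)$ we have
\[
\langle f,\cM\Lambda\psi\rangle=\int_Df_1^*\,\Lambda\psi_Z\,d\mu\,dZ-\eps\int_{Z=1}f_2^*\,\Lambda\psi\,d\mu .
\]
Move the operators $(Y^\alpha)^*$ onto $f^*$, and use $|\partial_Z\cdot|\leq\eps|\hn\cdot|$ and \eqref{eq:poinc}. This gives
\[
|\langle f,\cM\Lambda\psi\rangle|\leq C\eps\lambda^{k+1}\|f\|_{k+1,\lambda}\,N(\psi).
\]
We now argue as in Lions' lemma \cite{L}. In the Hilbert space with norm $N$ we can write $E(\phi,\Lambda\psi)=(\phi,\mathcal R\psi)$ for a linear map $\mathcal R$. Proposition \ref{p:high} shows $N(\mathcal R\psi)\geq\eps N(\psi)/C$. So $\mathcal R\psi\mapsto\langle f,\cM\Lambda\psi\rangle$ is a well-defined bounded functional. By the Riesz theorem there is $\phi$ with
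\begin{equation}\label{eq:lions}
B(\phi,\cM\Lambda\psi)=\langle f,\cM\Lambda\psi\rangle\ \text{ for all such $\psi$},\qquad N(\phi)\leq C\lambda^{k+1}\|f\|_{k+1,\lambda} .
\end{equation}

3. We remove $\cM$ and $\Lambda$. Both act in $y$ only. Let $W^j$ be the space of functions of $y$ with $Y^\alpha$-derivatives in $L^2(d\mu)$ for $|\alpha|\leq j$, and let $W^\infty=\bigcap_jW^j$. The operator $\Lambda$ is positive and uniformly elliptic. By Lax--Milgram and elliptic regularity it maps $W^\infty$ onto itself.

Fix $\vartheta\in C^\infty[0,1]$. Since $N_3(\phi)<\infty$, integration by parts in $y$ gives a function $e\in W^1$ with
\[
B(\phi,w\vartheta\psi_0)-\langle f,w\vartheta\psi_0\rangle=\int e\,\psi_0\,d\mu\qquad(\psi_0\in W^\infty).
\]
By \eqref{eq:lions}, $\int e\,(V+\chi)\psi_0\,d\mu=0$ for all $\psi_0\in W^\infty$. By density we may take $\psi_0=e$, which gives
\[
0=\int(\chi-\tfrac12\Div_\mu V)\,e^2\,d\mu .
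\]
The weight is positive by \eqref{eq:w}, so $e=0$. Hence $B(\phi,\zeta)=\langle f,\zeta\rangle$ for all products $\zeta=\vartheta(Z)\zeta_0(y)$ with $\zeta_0\in C_c^\infty$. The identity of Proposition \ref{p:lin} extends by density to $v=-\phi/(\eps rm\tau)$, and it shows $\cN'(H)v=f$.

4. By \eqref{eq:interp} and \eqref{eq:lions}, the terms of $\|v\|_{k,\lambda}$ with at most one $Z$ derivative are bounded by
\[
C\eps^{-1}\lambda^{-k}N(\phi)\leq C\lambda^2\|f\|_{k+1,\lambda} .
\]
For the others, differentiate $\cN_1'(H)v=f_1$ in $Z$. This is a second order differential equation, in which the coefficient of $v_{ZZ}$ is close to $-\dens_0/H_0$. So $v_{ZZ}$ is a linear combination of $\partial_Zf_1$ and of derivatives of $v$ of order at most $2$ with at most one $Z$ derivative. By \eqref{eq:hyp} the coefficients satisfy $|a|_j\leq C\lambda^j$ for $j\leq k$. Induction on the number of $Z$ derivatives gives \eqref{eq:inverse}.
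\end{proof}

\section{Existence for the nonlinear problem}\label{s:exist}

\begin{proof}[Proof of Theorem \ref{t:exist}]
1. Set
\[
a=d+8,\qquad b=4a+13+\ell,\qquad k=b+13,\qquad\lambda_n=\eps^{-(3/2)^n}.
\]
By Proposition \ref{p:approx} we can fix an approximate solution $H^a$, of sufficiently high order, so that $\|\cN(H^a)\|_{k+1}\leq\eps^{b+1}$ for large $M_i$. Take smoothing operators $\Pi_n$ with
\[
\|\Pi_nv\|_{i+j}\leq C\lambda_{n+1}^j\|v\|_i,\qquad\|v-\Pi_nv\|_2\leq C\lambda_{n+1}^{2-k}\|v\|_k .
\]
We define inductively
\[
H^{[n]}=H^a+\sum_{i<n}\Pi_iv_i,\qquad f_n=\cN(H^{[n]}),\qquad\cN'(H^{[n]})v_n=-f_n,
\]
and claim that
\begin{equation}\label{eq:ind}
\|f_n\|_{k+1,\lambda_n}\leq\lambda_n^{-b},\qquad\|v_n\|_j\leq\lambda_n^{j+3-b}\quad(0\leq j\leq k).
\end{equation}
The first inequality holds for $n=0$.

2. Assume the first inequality for $n$, and the second for all smaller indices. Then for $0\leq j\leq k$
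\[
|H^{[n]}-H^a|_{7+j}\leq C\sum_{i<n}\|\Pi_iv_i\|_{a+j}\leq C\lambda_n^j\sum_{i<n}\lambda_i^{a+3-b}\leq\eps^2\lambda_n^j .
\]
So Proposition \ref{p:linex} applies with $\lambda=\lambda_n$. It gives $v_n$, and the second inequality for $n$ once $1/\eps$ exceeds the constant in \eqref{eq:inverse}.

The operator $\cN$ has second order. By Taylor's formula, $f_{n+1}=\cN'(H^{[n]})(\Pi_nv_n-v_n)$ plus a quadratic remainder. Hence
\[
\|f_{n+1}\|_0\leq C\lambda_{n+1}^{2-k}\|v_n\|_k+C\|v_n\|_a^2\leq C\lambda_n^{6-b-k/2}+C\lambda_n^{2(a+3-b)} .
\]
Moser's estimate for composite functions gives
\[
\|f_{n+1}\|_{k+1}\leq C\big(1+\|H^{[n+1]}-H^a\|_{k+3}\big)\leq C\lambda_{n+1}^3\lambda_n^{k+3-b},
\]
so $\lambda_{n+1}^{-k-1}\|f_{n+1}\|_{k+1}\leq C\lambda_n^{6-b-k/2}$. By the choice of $b$ and $k$, both exponents $6-b-\frac k2$ and $2(a+3-b)$ are at most $-\frac32b-\frac12$. Interpolation now gives
\[
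\|f_{n+1}\|_{k+1,\lambda_{n+1}}\leq C\lambda_n^{-1/2}\lambda_{n+1}^{-b}\leq\lambda_{n+1}^{-b} .
\]
This proves \eqref{eq:ind}.

3. By \eqref{eq:ind} the series $\sum\Pi_nv_n$ converges in $\|\cdot\|_{\ell+d+1}$. The limit $H$ of the $H^{[n]}$ satisfies
\[
\cN(H)=0,\qquad|r^s(H-H^a)|_\ell\leq C\eps .
\]
With Propositions \ref{p:cone} and \ref{p:approx} this proves the estimate for $H$ in (i), and all of (iii).

In particular $H$ and $(ZH)_Z$ are uniformly positive, so \eqref{eq:layer} is a $C^\ell$ diffeomorphism of $D$ onto a layer along the wall. Its outer boundary is a graph over $\vx'$, because the derivative of $y\mapsto y+h(y,1)m\nabla F$ is uniformly close to the identity. By \eqref{eq:vel}, $|\vu-\vu_0|_{\ell-1}\leq C\delta$. Hence $\dens=\dens_0+O(\delta)>\eps$, and we have a bow shock flow. Formula \eqref{eq:standoff} follows from \eqref{eq:Theta}, which gives $\dens_0H_0=1/\Delta F$ at $y=0$.

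4. By (i), $|M^2-p^2/p_*^2|_{\ell-1}\leq C\delta$. Each nonconstant trajectory of $\nabla F$ runs from the origin, where $p=0$, to infinity, where $p\to\kappa$. By (W2) it can meet $\{p=p_*\}$ only transversally and with $p$ increasing. So it never does if $\kappa<p_*$, and it does exactly once if $\kappa>p_*$.

In the first case $\sup p<p_*$, and the flow is uniformly subsonic. In the second case the trajectories identify $\{p=p_*\}$ with a small sphere around the origin, and $|p-p_*|$ has a positive lower bound outside any neighbourhood of that set. By the implicit function theorem along the trajectories, the sonic set is a $C^{\ell-1}$ graph of size $O(\delta)$ over $\{p=p_*\}\times[0,1]$.

Finally $H_Z=O(\eps)$ by \eqref{eq:G}, so $\vu\cdot\nabla_{\vx}Z$ is bounded. On the sonic set we therefore have
\[
\vu\cdot\nabla_{\vx}M^2=m^2p_*^{-2}\,\nabla F\cdot\nabla(p^2)+O(\delta)>0 .\qedhere
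\]
\end{proof}

\section{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:unique}]
Constants may now depend on $L$. Steps 1 and 2 apply equally to the whole wall and to a cap.

1. Let $H$ satisfy \eqref{eq:class} and $\cN(H)=0$. By \eqref{eq:G}, $H_Z=\eps\cG(H)$, so $|H_Z|_5\leq C\eps$. Hence
\[
|(ZH)_ZJ^y-H(\cdot,1)\dens_0m\nabla F|_5\leq C\delta ,
\]
and $\cN_2=0$ gives $|\cT H(\cdot,1)-1|_4\leq C\delta$. By Proposition \ref{p:transport},
\begin{equation}\label{eq:near}
|H-H_0|_4\leq C\delta .
\end{equation}

2. Let $H^0,H^1$ be two such solutions. Put $v=H^1-H^0$ and $H^t=H^0+tv$, and mark the quantities of Proposition \ref{p:lin} for $H^t$ with the index $t$. By \eqref{eq:near} and the Lipschitz property of $\cG$,
\[
\eps^{-1}v_Z=\cG(H^1)-\cG(H^0)\qquad\text{and}\qquad\eps^{-1}H^t_Z-\cG(H^t)
\]
are $O(\delta)$ in $|\cdot|_2$. Since $\tau=1-ZH_Z/(ZH)_Z$, this shows
\[
|\tau^t/\tau^0-1|_2\leq C\eps\delta,\qquad|\cN_1(H^t)|_2\leq C\eps\delta .
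\]
Put $\phi=-\eps rm\tau^0v$ and $\varsigma^t=\tau^t/\tau^0$. For every test function,
\[
0=\int_0^1\langle\cN'(H^t)v,\zeta\rangle\,dt=\int_0^1B^t(\varsigma^t\phi,\zeta)\,dt=:B(\phi,\zeta).
\]
This $B$ has the form \eqref{eq:B}, with
\[
\ba=\int_0^1\varsigma^t\ba^t\,dt,\qquad\bb=\int_0^1\big(\varsigma^t\bb^t+\ba^t\hn\varsigma^t\big)dt,\qquad V=\int_0^1\varsigma^t|_{Z=1}V^t\,dt .
\]
By the preceding estimates it is $\eta$-close with $\eta=C\delta$.

3. For flows over the whole wall choose $k=0$ and $\beta_\infty=d+2$ in Proposition \ref{p:mult}. Since $|\phi/r|_2$ is finite, so is $N_1(\phi)$, and by density we may take $\zeta=\cM\phi$. Proposition \ref{p:basic} gives $\phi=0$, so $H^0=H^1$.

4. For a cap $\{r\leq r_1\}$ use the same multiplier and take $\zeta=\theta(r)\cM\phi$. Here $\theta\geq0$ is smooth and nonincreasing and vanishes near $r_1$. We require that $\theta_1:=-r\theta'\geq0$ be supported in a fixed collar of the rim on whose closure $p>p_*$.

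Repeat the proof of Proposition \ref{p:basic}. The terms in which $\theta$ is not differentiated give \eqref{eq:basic} with the extra weight $\theta$. With $\xi=\hn\phi$, the remaining terms are
\begin{multline*}
\eps\int_D\theta_1\Big(\tfrac12p^2\ba_0(\xi)-\ba_0(\xi_0,\xi)\,\nabla F\cdot\xi'+O(\eta|\xi|^2+|\phi||\xi|+\phi^2)\Big)d\mu\,dZ\\
+\tfrac12\int_{Z=1}\theta_1\big(p^2(q_0+\chi)+O(\eta)\big)\phi^2\,d\mu .
\end{multline*}
The leading part of the first integrand is
\[
\frac{H_0p^2}{2m}\Big(-K\xi_\parallel^2+|\xi_\perp|^2+H_0^{-2}\xi_Z^2\Big),
\]
which is positive definite in the collar because $K<0$ there. Also $q_0+\chi\geq c_1$. The inequalities \eqref{eq:poinc} hold with any weight that depends only on $y$. So the remaining terms have nonnegative sum for small $\eta$, independently of $\theta$. We conclude that $\phi=0$ wherever $\theta>0$, hence over the whole cap.
\end{proof}

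\section{Bounded bodies}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
After a translation the windward side is the graph of a smooth function $F_0$ on a convex open set $U$. It satisfies $\nabla^2F_0>0$, has its minimum $F_0(0)=0$, and $\nabla F_0$ maps $U$ onto $\RR^d$. Choose open sets $U_1\Subset U_2\Subset U$ so that $U_1$ contains the projection of $\Sigma$ and the compact set $\{|\nabla F_0|\leq p_*\}$.

Let $F_2$ be the supremum of the tangent planes of $F_0$ at the points of $\overline{U_2}$. Choose $\kappa>\max_{\overline{U_2}}|\nabla F_0|$, so that $\kappa>p_*$. For a large constant $C_1$, the convex function
\[
F_3=\max\{F_2,\ \kappa|y|-C_1\}
\]
equals $F_0$ on $U_2$ and equals $\kappa|y|-C_1$ near infinity. Let $F_4$ be a mollification of $F_3$. With a cutoff $\theta\in C_c^\infty(U_2)$ equal to $1$ on $U_1$, put
\[
F=\theta F_0+(1-\theta)F_4 .
\]
If the mollification radius is small, $F$ is $C^2$-close to $F_0$ on the support of $\theta$, and it equals $F_4$ elsewhere. So $F$ is smooth and convex, and it satisfies (W3).

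For a convex function the level sets of the gradient are convex. Since $\nabla^2F>0$ on $U_1$, a value that $\nabla F$ takes in $U_1$ is taken nowhere else. Hence $\{p\leq p_*\}\subset U_1$, which gives (W1) and (W2). Now apply Theorem \ref{t:exist} to $F$ and restrict the flow to the layer over $U_1$, where the wall is that of the given body.
\end{proof}

\end{document}
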